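\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Scal}{\mathcal S}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Fractional Sobolev regularity for isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L65; Secondary 35B65, 35B40, 76N15}
\keywords{Isentropic Euler equations, regularizing effect, vacuum, compensated compactness, decay of periodic solutions}

\begin{document}

\begin{abstract}
We prove that bounded entropy solutions of the one-dimensional isentropic Euler equations belong locally to a fractional Sobolev space, with a uniform estimate. The result holds for every adiabatic exponent $\gamma>1$, needs no smallness, and allows vacuum. As an application, bounded periodic entropy solutions of any size approach their mean in $L^2$ at the Glimm--Lax rate $1/t$. For strictly hyperbolic, genuinely nonlinear $2\times2$ systems, we also prove the optimal $B^{1/3}_{3,\infty}$ estimate for solutions with finite entropy production. The proof of the main theorem takes the classical compactness theorem as qualitative input and turns it into a power law by an iteration at variable scales.
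\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the smoothing effect of nonlinearity in the system
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_x(\rho u)=0,\qquad
\partial_t(\rho u)+\partial_x\bigl(\rho u^2+p(\rho)\bigr)=0,
\end{equation}
where $p(\rho)=\theta^2\rho^\gamma/\gamma$, $\gamma>1$, and $\theta=(\gamma-1)/2$. Uniformly bounded entropy solutions form a precompact subset of $L^1_{\rm loc}$. We ask whether this compactness comes from a gain of a fractional derivative, as it does for scalar conservation laws \cite{LPTscalar}. We show that it does, for every $\gamma>1$.

The compactness theorem is due to DiPerna \cite{DiPernaGas}, Ding, Chen, and Luo \cite{DCL}, Lions, Perthame, and Tadmor \cite{LPT}, and Lions, Perthame, and Souganidis \cite{LPS}, in different ranges of $\gamma$. Its proofs reduce a Young measure to a point and give no rate. When $\gamma=3$, the kinetic formulation involves only free transport, and velocity averaging gives Sobolev regularity \cite{LPT,JP}. For other exponents, the kinetic speed depends on the solution. Golse \cite{Golse} obtained a logarithmic modulus of continuity in the mean for a class of admissible solutions that stay away from vacuum, when $1<\gamma<3$.

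For general genuinely nonlinear $2\times2$ systems, Glimm and Lax \cite{GL} constructed solutions that instantly become $BV$, provided the data have small oscillation. Without smallness, but assuming strict hyperbolicity, Ancona, Marconi, and Talamini \cite{AMT} proved that solutions with finite entropy production have vanishing mean oscillation outside a set of dimension at most one. To our knowledge, Sobolev regularity of large solutions has remained open, both for \eqref{eq:euler} with general $\gamma$ and for general $2\times2$ systems.

\subsection{Definitions and main result}

We write $U=(\rho,m)$, $m=\rho u$, and set $u=0$ at vacuum. Let
\[
\nu=\frac1{\gamma-1},\qquad c=\rho^\theta,\qquad w=u+c,\qquad z=u-c,
\]
so that $\rho=c^{2\nu}$. We say that $U$ has \emph{range in} a compact interval $I$ if $[z,w]\subset I$ almost everywhere on $\{\rho>0\}$. Let $\omega$ be the probability measure on $(-1,1)$ proportional to $(1-s^2)^{\nu-1/2}ds$. The weak entropy pair generated by a continuous function $g=g(v)$ is
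\[
A^g(U)=(\eta^g,q^g)=\rho\int g(u+cs)\,(1,\,u+\theta cs)\,d\omega(s).
\]
As in \cite{LPT,LPS}, an \emph{entropy solution} is a measurable $U$ with range in some compact interval such that $\partial_t\eta^g+\partial_xq^g\le0$ in distributions for every convex $g$. The choices $g=\pm1,\pm v$ give \eqref{eq:euler}. Global entropy solutions exist for all data with bounded density and velocity \cite{LPT,LPS}. Write $Q_r=(-r,r)^2$ and $Q=Q_1$.

\begin{theorem}\label{thm:main}
For every $\gamma>1$ there are $\alpha\in(0,1)$ and $C<\infty$, depending only on $\gamma$, such that every entropy solution in $Q$ with range in $[-1,1]$ satisfies
\begin{equation}\label{eq:main}
\int_{Q_{1/2}}|U(y+e)-U(y)|\,dy\le C|e|^\alpha,\qquad e\in\R^2,\quad |e|\le1/8.
\end{equation}
Consequently, every entropy solution belongs to $W^{\beta,1}_{\rm loc}$ for all $\beta<\alpha$.
\end{theorem}

Other domains and ranges are covered by scaling. The exponent comes from a compactness argument. It is not explicit, and we do not claim that it is optimal.

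\subsection{Contribution and proof strategy}

We follow the qualitative-to-quantitative principle of Sobral, Teixeira, and Urbano \cite{STU}, who developed it for degenerate elliptic equations from earlier work of Sobral and Teixeira. The principle has three steps. One first identifies all limits of normalized solutions, including those for which a parameter of the normalization degenerates. Qualitative information about the limits then gives an improvement at a scale that depends on the solution but is bounded below. Finally, one iterates. We also take from \cite[Section~3]{STU} the idea of stopping the iteration when it reaches a nondegenerate state.

Here the parameter that may degenerate is the mean density, measured against the length of the range. If it stays positive, the classical theorem gives strong convergence. If it tends to zero, that theorem says nothing, and we prove that the normalized limit is a gas with a single velocity. It follows that every solution improves on some cell of definite size: the mean density halves, or the range halves, or the solution is close to a state of positive density. Improving on one cell at each step is enough for a power law.

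Closeness in $L^1$ to a state of positive density does not rule out small pockets of vacuum. To stop the iteration, we construct entropy pairs that vanish near the given state and detect these pockets. A De Giorgi argument then bounds their measure by a power of the energy dissipation.

We use several known tools. The div--curl inequality below is a form of Varadhan's interaction identity, which was applied to increments in \cite{Golse,GP}. De Giorgi iterations for scalar conservation laws appear in \cite{Silvestre}. One-sided entropies for systems are used in \cite{Serre,PT,AMT}. The last step of Lemma~\ref{lem:limits} is a transition layer estimate in the spirit of \cite{BJ}.

\subsection{Further main results}

Chen and Frid \cite{CF} deduced from compactness that periodic entropy solutions converge to their mean, without a rate. For small data, the solutions of Glimm and Lax decay like $1/t$. We obtain this rate with no restriction on the size.

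\begin{theorem}\label{thm:decay}
Let $U$ be an entropy solution in $(0,\infty)\times\R$, with period $1$ in $x$ and range in $[-1,1]$. Let $\bar U=(\bar\rho,\bar m)$ be its spatial mean, with $\bar\rho>0$. Then
\[
\norm{U(t,\cdot)-\bar U}_{L^2(0,1)}\le\frac{C(\gamma,\bar\rho)}t\qquad\text{for a.e. }t>0.
\]
\end{theorem}

Our last result gives the optimal exponent when strict hyperbolicity holds and all entropy productions are controlled. Its proof is direct. Consider a smooth $2\times2$ system $\partial_tU+\partial_xF(U)=0$ whose Riemann invariants $(w,z)$ are smooth coordinates on a compact rectangle $R$. Denote the corresponding speeds by $\lambda,\lambda^*$, so that entropy pairs are the solutions of
\begin{equation}\label{eq:pairs}
q_w=\lambda\eta_w,\qquad q_z=\lambda^*\eta_z.
\end{equation}

\begin{theorem}\label{thm:general}
Assume that $\lambda\ne\lambda^*$, $\lambda_w>0$, and $\lambda^*_z>0$ on $R$. Let $U\colon Q\to R$ be a weak solution, and suppose that for some finite measure $\mu$ and all smooth entropy pairs,
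\begin{equation}\label{eq:finite}
|\partial_t\eta(U)+\partial_xq(U)|\le\norm\eta_{C^2(R)}\,\mu .
\end{equation}
Then, with $C$ depending only on the system and on $R$,
\[
\int_{Q_{1/2}}|U(y+e)-U(y)|^3\,dy\le C\bigl(1+\mu(Q)\bigr)|e|,\qquad|e|\le1/8.
\]
\end{theorem}

A single shock shows that the power of $|e|$ cannot be raised. If the system has a uniformly convex entropy, \eqref{eq:finite} holds locally for the vanishing viscosity limits of \cite{DiPerna} whose approximations take values in $R$. The scalar counterpart is due to Golse and Perthame \cite{GP}; see also \cite{GJO}.

\subsection{Paper organization}

Section~\ref{sec:main} derives Theorem~\ref{thm:main} from an estimate near states of positive density, which is proved in Section~\ref{sec:flat}. Theorems~\ref{thm:decay} and~\ref{thm:general} are proved in Sections~\ref{sec:decay} and~\ref{sec:general}. The letters $C$ and $\kappa$ denote large and small positive constants that do not depend on the solution.

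\section{Uniform estimates for isentropic gas dynamics}\label{sec:main}

Let $\Scal$ be the class of entropy solutions in $Q$ with range in $[-1,1]$. Our qualitative input is the following result of \cite{DiPernaGas,DCL,LPT,LPS}:
\begin{equation}\label{eq:compactness}
\Scal\text{ is precompact in }L^1(Q;\R^2).
\end{equation}
More precisely, these works show that a probability measure on states of bounded range that satisfies Tartar's commutation relation for all weak entropy pairs is a Dirac mass in $(\rho,m)$. Murat's lemma and the div--curl lemma give that relation for any sequence in $\Scal$, by \eqref{eq:production} and \eqref{eq:cutoff} below.

\subsection{Shifted solutions and a div--curl inequality}

For fields $A=(\eta,q)$ and $\tilde A=(\tilde\eta,\tilde q)$, set
\[
\diver A=\partial_t\eta+\partial_xq,\qquad A\wedge\tilde A=\eta\tilde q-q\tilde\eta .
\]
We write $\nabla=(\partial_t,\partial_x)$, $\Delta_hA(t,x)=A(t,x+h)-A(t,x)$, and $\norm{\cdot}$ for the total variation of a measure. From the definition,
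\begin{equation}\label{eq:wedge}
A^g\wedge A^{\tilde g}=\theta\rho^2c\iint(s'-s)\,g(u+cs)\,\tilde g(u+cs')\,d\omega(s)\,d\omega(s').
\end{equation}

The energy dissipation of an entropy solution is the measure $\mu=-\diver A^{v^2/2}\ge0$. Since $\norm{g''}_\infty v^2/2\pm g$ is convex,
\begin{equation}\label{eq:production}
|\diver A^g|\le\norm{g''}_\infty\,\mu .
\end{equation}
If $g$ is convex and $\psi\ge0$ is Lipschitz with compact support, then $\diver(\psi A^g)\le A^g\cdot\nabla\psi$. The left side has total mass zero, so
\begin{equation}\label{eq:cutoff}
\norm{\diver(\psi A^g)}\le2\int(A^g\cdot\nabla\psi)_+ .
\end{equation}

A \emph{cell} of width $r$, shift $u_0$, and amplitude $V\in(0,1]$ is a parallelogram $\Gamma(Q)$, where
\[
\Gamma(t,x)=(t_0+rt/V,\ x_0+rx+u_0rt/V).
\]
Squares are the cells with $u_0=0$ and $V=1$. The \emph{normalization} of $U$ on the cell is the entropy solution $\tilde U$ in $Q$ given by $\tilde c=(c\circ\Gamma)/V$ and, off vacuum, $\tilde u=(u\circ\Gamma-u_0)/V$. It satisfies
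\begin{equation}\label{eq:scaling}
\tilde\rho=V^{-2\nu}\rho\circ\Gamma,\qquad\tilde\mu(Q)=r^{-1}V^{-2\nu-2}\mu(\Gamma(Q)).
\end{equation}
The reflection $(x,u)\mapsto(-x,-u)$ also preserves entropy solutions. It exchanges $w$ and $-z$.

\begin{lemma}\label{lem:divcurl}
Let $A,\tilde A$ be bounded, compactly supported fields whose divergences are finite measures. Put $P(A)=\operatorname*{ess\,sup}_t\sup_{x<x'}|\int_x^{x'}\eta(t,\cdot)|$. Then
\begin{equation}\label{eq:divcurl}
\Bigl|\int A\wedge\tilde A\Bigr|\le P(A)\norm{\diver\tilde A}+P(\tilde A)\norm{\diver A}.
\end{equation}
Moreover, $P(A)\le\norm{\diver A}+2(\norm A_\infty\norm\eta_1)^{1/2}$. If $\eta\ge0$, then $P(A)\le\norm{\diver A}$.
\end{lemma}

\begin{proof}
By mollification we may assume that the fields are smooth. Let $\Phi=\int_{-\infty}^x\eta$ and $\tilde\Phi=\int_x^\infty\tilde\eta$. Since $\partial_t\Phi=-q+\int_{-\infty}^x\diver A$, integration by parts gives
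\[
\int A\wedge\tilde A=-\int\Phi\diver\tilde A-\int\tilde\Phi\diver A .
\]
This proves \eqref{eq:divcurl}. The function $G(t)=\int_x^{x'}\eta(t,\cdot)$ satisfies
\[
|G(t)|\le|G(t')|+2\norm A_\infty|t-t'|+\norm{\diver A}.
\]
Average over $t'\in(t,t+\tau)$ and optimize in $\tau$. If $\eta\ge0$, then $0\le G(t)\le\int_\R\eta(t,\cdot)\le\norm{\diver A}$.
\end{proof}

For a fixed smooth cutoff $\psi$ and bounded $A$, a change of variables gives $P(\psi\Delta_hA)\le Ch\norm A_\infty$. Hence, for $g,\tilde g$ in a bounded subset of $C^2$,
\begin{equation}\label{eq:two-point}
\Bigl|\int\psi^2\,\Delta_hA^g\wedge\Delta_hA^{\tilde g}\Bigr|\le Ch\bigl(1+\mu(Q')\bigr),
\end{equation}
where $Q'$ is any set containing the support of $\psi$ and its translate by $(0,h)$.

\subsection{Limits of normalized solutions}

Call a sequence $U_n\in\Scal$ \emph{homogeneous}, with weights $\delta_n>0$, if for every continuous $g$ the fields $A^g(U_n)/\delta_n$ converge in distributions to a constant vector $\bar A^g$, and $\bar\eta^1=1$. Then $\limsup\delta_n\le1$, and $\bar\eta^g=\int g\,df$ for a probability measure $f$ on $[-1,1]$. We write $\bar u=\int v\,df$. The measures $\mu_n/\delta_n$ are nonnegative and tend to zero in distributions, so their mass on compact sets tends to zero. We often omit the index $n$ from $\rho,u,c$.

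\begin{lemma}\label{lem:limits}
Let $U_n$ be homogeneous, with $\delta_n\to\bar\rho$.
\begin{enumerate}
\item If $\bar\rho>0$, then $U_n$ converges in $L^1(Q)$ to a constant state $\bar U$, and $f$ is supported in $[\bar z,\bar w]$.
\item If $\bar\rho=0$, then $f$ is a Dirac mass.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:compactness}. Assume that $\delta_n\to0$, and let $0\le\psi\in C_c^\infty(Q)$.

\smallskip
\noindent\emph{The commutation relation.}
We have $A^1\wedge A^{1+v}=\rho p=\theta^2\rho^2c^2/\gamma$. Lemma~\ref{lem:divcurl} and \eqref{eq:cutoff} therefore give
\begin{equation}\label{eq:higher}
\int\psi^2\rho^2c^2\le C\delta_n^2 .
\end{equation}
For every $\ell>0$, $\rho c\le\ell\rho+C_\ell\rho^2c^2$. Thus $\rho c/\delta_n\to0$ in $L^1_{\rm loc}$, and $\bar q^g=\int vg\,df$.

Let $g\ge0$ be smooth and put $B_n=\psi(A^g/\delta_n-\bar A^g)$. Then $\norm{\diver B_n}\le C$. We claim that $P(B_n)\to0$. By the last assertion of Lemma~\ref{lem:divcurl}, applied to a cutoff of $A^1$, the mass of $\rho/\delta_n$ on time slices of $\operatorname{supp}\psi$ is uniformly bounded. So, for smooth $\varphi(x)$, the time derivative of $\delta_n^{-1}\int\varphi\psi\eta^g\,dx$ is a uniformly bounded function plus a measure of mass $o(1)$. These integrals therefore converge in $L^\infty(dt)$. Since $\eta^g\ge0$, we can bound indicators of intervals from above and below by finitely many such $\varphi$, to any prescribed accuracy. The claim follows.

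By \eqref{eq:divcurl} and linearity, for all smooth $g,\tilde g$,
\begin{equation}\label{eq:tartar}
\delta_n^{-2}\int\psi^2A^g\wedge A^{\tilde g}\longrightarrow\int\psi^2\cdot\iint(v'-v)g(v)\tilde g(v')\,df(v)\,df(v').
\end{equation}

\smallskip
\noindent\emph{Concentration at a single state.}
Suppose that $f$ is not a Dirac mass. Take $\psi>0$ on $\overline Q_{1/2}$ with $\int\psi^2=1$. Push the measure $\theta\delta_n^{-2}\psi^2\rho^2c^2\,dt\,dx$ forward by $(u,c)$. By \eqref{eq:higher}, a subsequence converges weakly to a finite measure $\sigma$ on $\{c\ge0,\ |u|+c\le1\}$. By \eqref{eq:wedge} and \eqref{eq:tartar},
\[
\iint(v-v')^2G(v,v')\,df\,df=\int\!\iint(s-s')^2G(u+cs,u+cs')\,d\omega\,d\omega\,d\sigma(u,c)
\]
for all polynomials $G$, and hence for all bounded Borel $G$. Taking the indicator of the diagonal shows that $\sigma\{c=0\}=0$. Let $\omega_{u,c}$ be the image of $\omega$ under $s\mapsto u+cs$. Off the diagonal, we obtain
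\begin{equation}\label{eq:rankone}
f\otimes f=\int\omega_{u,c}\otimes\omega_{u,c}\;c^{-2}\,d\sigma(u,c).
\end{equation}
The right side vanishes on Lebesgue null sets. An atom of $f$ at $v_0$ would give positive mass to $\{v_0\}\times(\R\setminus\{v_0\})$ on the left. So $f$ has no atoms, and \eqref{eq:rankone} holds on the whole plane.

Testing with $g\otimes g$, we see that $\int g\,df=0$ implies $\int g\,d\omega_{u,c}=0$ for $\sigma$-a.e.\ $(u,c)$. Thus $\omega_{u,c}$ has the same mean and variance as $f$. It follows that $\sigma$ is concentrated at one point $(\bar u,c_0)$, with $c_0>0$.

\smallskip
\noindent\emph{A transition layer is needed.}
Let $d=|(u,c)-(\bar u,c_0)|$ and $G_n=\{d<c_0/2\}\cap Q_{1/2}$. We have shown that
\begin{equation}\label{eq:concentration}
\int_{Q_{1/2}}d\,\rho^2c^2=o(\delta_n^2).
\end{equation}
Let $M(U)$ be the matrix with rows $A^1,A^v$. Its value $M_0$ at $(\bar u,c_0)$ is invertible, since $\det M=\rho p$. Put $S_n=M(U_n)-\one_{G_n}M_0$. We have $|S_n|\le Cd$ on $G_n$, and $|S_n|\le C\rho$ elsewhere. Since $\rho^{\gamma+1}=\rho^2c^2$, in both cases $|S_n|^{\gamma+1}\le Cd\rho^2c^2$. Moreover, \eqref{eq:euler} gives
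\[
\nabla\one_{G_n}=-M_0^{-1}\diver S_n\qquad\text{in }Q_{1/2}.
\]
We use Ne\v cas' inequality: on a square, and for $1<r<\infty$, the $L^r$ distance of a function from its mean is bounded by a constant times the $W^{-1,r}$ norm of its gradient \cite[Section~III.3]{Galdi}. By \eqref{eq:higher}, $|G_n|\to0$. Taking $r=\gamma+1$, we get
\[
|G_n|\le C\int_{Q_{1/2}}|S_n|^{\gamma+1}=o(\delta_n^2).
\]
With \eqref{eq:concentration}, this gives $\int_{Q_{1/2}}\rho p=o(\delta_n^2)$. Now apply \eqref{eq:tartar} with $g=1$, $\tilde g=v$, and a cutoff supported in $Q_{1/2}$. The variance of $f$ must vanish, a contradiction.
\end{proof}

The next lemma turns information about $f$ into a pointwise bound. It expresses the fact that a small amount of fast gas cannot pass through the bulk.

\begin{lemma}\label{lem:range}
Let $U_n$ be homogeneous, with $f$ supported in $[v_-,v_+]$, and let $\varepsilon\in(0,1)$. For large $n$, the restriction of $U_n$ to $Q_{1/4}$ has range in $[v_--\varepsilon,v_++\varepsilon]$.
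\end{lemma}

\begin{proof}
By reflection, it suffices to bound $w$ from above. Constants may depend on $\varepsilon$. Let $g_i=(v-k)_+^i$, $i=1,2$. Symmetrizing \eqref{eq:wedge} and restricting to $s,s'>1-\ell/2$ gives, for $0<\ell<1$,
\begin{equation}\label{eq:upper-det}
\begin{aligned}
A^{g_1}\wedge A^{g_2}&=\frac\theta2\rho^2c^2\iint(s-s')^2g_1(u+cs)g_1(u+cs')\,d\omega\,d\omega\\
&\ge\kappa\,\ell^{2\nu+5}\rho^2c^2\one_{\{w>k+\ell\}} .
\end{aligned}
\end{equation}
Take $k=v_+$ and a fixed cutoff. Since $\int g_i\,df=0$, Lemma~\ref{lem:divcurl} and \eqref{eq:cutoff} give
\begin{equation}\label{eq:start}
\int_{Q_{3/4}\cap\{w>v_++\varepsilon/2\}}\rho^2c^2=o(\delta_n^2).
\end{equation}

Let $\Phi_n$ be the Lipschitz function with $\nabla\Phi_n=(-m,\rho)/\delta_n$ and zero mean on $Q_{1/2}$. It converges in distributions to $x-\bar ut$. Since $|m|\le\rho$, it is nondecreasing in every direction $(t,x)$ with $|t|\le x$, so the convergence is locally uniform. Thus $Y_n=x-\bar ut-\Phi_n\to0$ locally uniformly.

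Let $k\in[v_++\varepsilon/2,v_++\varepsilon]$ and $g\in\{g_1,g_2\}$. Then
\[
A^g\cdot\nabla Y_n=(u-\bar u)\eta^g+(1-\rho/\delta_n)(q^g-u\eta^g).
\]
Because $g$ is nondecreasing and Lipschitz on $[-1,1]$, and $\omega$ is even,
\[
0\le q^g-u\eta^g\le C\rho c^2\one_{\{w>k\}}.
\]
If $w>k$ and $u-\bar u<\varepsilon/4$, then $c>\varepsilon/4$, and so $\eta^g\le C\rho^2c^2$. In all cases,
\[
A^g\cdot\nabla Y_n\ge\frac\varepsilon4\eta^g-\frac C{\delta_n}\rho^2c^2\one_{\{w>k\}}.
\]
In $Q_{3/4}$, define $\zeta=1-4(t^2+x^2)-KY_n$. Since $|A^g|\le C\eta^g$, a large fixed $K$ gives
\begin{equation}\label{eq:barrier}
A^g\cdot\nabla\zeta\le C\delta_n^{-1}\rho^2c^2\one_{\{w>k\}}.
\end{equation}
For large $n$, we have $Q_{1/4}\subset\{\zeta>1/4\}$ and $\{\zeta>0\}\subset Q_{2/3}$. Set
\[
l_j=\frac{1-2^{-j}}4,\qquad k_j=v_++\varepsilon-2^{-j-1}\varepsilon,\qquad
X_j=\delta_n^{-2}\int_{\{\zeta>l_j,\ w>k_j\}}\rho^2c^2 .
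\]
Take $k=k_j$ and $\psi=(\zeta-l_j)_+$. By \eqref{eq:cutoff} and \eqref{eq:barrier}, $\norm{\diver(\psi A^{g_i})}\le C\delta_nX_j$. Lemma~\ref{lem:divcurl} and \eqref{eq:upper-det} then yield $X_{j+1}\le C^{j+1}X_j^2$. By \eqref{eq:start}, $X_0$ is as small as we wish for large $n$, and then $X_j\to0$. Hence $w\le v_++\varepsilon$ a.e.\ on $Q_{1/4}\cap\{\rho>0\}$.
\end{proof}

\subsection{Improvement on a variable scale}

An entropy solution in $Q$ is \emph{$\varepsilon$-flat} if it has range in $[-1-\varepsilon,1+\varepsilon]$ and $\int_Q|\rho-1|\le\varepsilon$. The following estimate, proved in Section~\ref{sec:flat}, will stop the iteration.

\begin{proposition}\label{prop:flat}
There are $\varepsilon_0,\alpha_0\in(0,1)$, depending only on $\gamma$, such that every $\varepsilon_0$-flat solution satisfies
\[
\int_{Q_{1/4}}|\Delta_h\rho|\le C\bigl(h+\mu(Q)\bigr)^{\alpha_0},\qquad0<h<1/8.
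\]
\end{proposition}

\begin{lemma}\label{lem:improvement}
There is $n_0=n_0(\gamma)$ with the following property. If $U\in\Scal$ has mean density $\delta>0$ on $Q$, then $Q$ contains a cell of width and amplitude at least $1/n_0$ for which one of these alternatives holds:
\begin{enumerate}
\item[(i)] the cell is a square, on which the mean density is at most $\delta/2$;
\item[(ii)] the cell has amplitude $1/2$, and the normalization of $U$ on it belongs to $\Scal$;
\item[(iii)] the normalization of $U$ on the cell is $\varepsilon_0$-flat.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $U_n$, with mean density $\delta_n$, violates the statement for $n_0=n$. Along a subsequence, $A^g(U_n)/\delta_n$ converges weakly to a vector measure $\mathcal A^g$ for every continuous $g$. Let $\varrho$ be the limit of $\rho_n/\delta_n$. Then $|\mathcal A^g|\le C\norm g_\infty\varrho$. The failure of (i) implies that $\varrho$ dominates half of Lebesgue measure.

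By Lebesgue's differentiation theorem, applied for a countable dense set of $g$, there is $y_0\in Q$ at which the blow-ups of every $\mathcal A^g$ converge to a constant multiple of Lebesgue measure. The density $\varrho(y_0)$ is at least $1/2$. A diagonal argument gives $r_j\to0$ and indices $n_j$, with $r_jn_j\to\infty$, such that
\[
U'_j(y)=U_{n_j}(y_0+r_jy)
\]
is homogeneous with weights $\varrho(y_0)\delta_{n_j}$. We may assume that these weights converge to some $\bar\rho$.

If $\bar\rho=0$, Lemmas~\ref{lem:limits} and~\ref{lem:range} show that $U'_j$ eventually has range in $[\bar u-1/2,\bar u+1/2]$ on $Q_{1/4}$. So (ii) holds on a fixed cell in $Q_{1/4}$ with shift $\bar u$. If $\bar\rho>0$, the same lemmas give (iii) on a fixed cell in $Q_{1/4}$ with shift $\bar u$ and amplitude $\bar c$. In the original variables, these cells have width and amplitude at least $1/n_j$ for large $j$. This contradicts the choice of $U_{n_j}$.
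\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $U\in\Scal$ with mean density $\delta$, let
\[
O_h(U)=\frac1{|Q|}\int_{Q\cap(Q-(0,h))}|\Delta_h\rho| .
\]
We first show that, for a small $\alpha\le\min\{\alpha_0,1/4\}$,
\begin{equation}\label{eq:claim}
O_h(U)\le C\delta^{1/2}\bigl(h+\mu(Q)\bigr)^\alpha,\qquad0<h\le2.
\end{equation}
Fix $h_0>0$. Let $K$ be the best constant in \eqref{eq:claim} over all $U\in\Scal$ and $h\ge h_0$. It is finite, since $O_h\le2\delta$ and $\delta\le1$. We shall bound $K$ independently of $h_0$.

\smallskip
\noindent\emph{Decomposition.}
Fix $U$ with $\delta>0$ and $\mu(Q)<\infty$. In cases (i) and (ii) of Lemma~\ref{lem:improvement}, let $\Pi_0=\Gamma(Q)$ be the selected cell. In case (iii), let $\Pi_0=\Gamma(Q_{1/4})$. Decompose $Q\setminus\overline\Pi_0$, up to a null set, into maximal dyadic subsquares $\Pi_i$ of $Q$, $i\ge1$. For $i\ge0$, let $r_i$ be the width of $\Pi_i$, let $\delta_i$ be the mean density on it, and let $\beta_i=|\Pi_i|/|Q|$. Both $r_0$ and $\beta_0$ are bounded below in terms of $\gamma$.

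For $i\ge1$, the square $\Pi_i$ lies within distance $Cr_i$ of $\partial\Pi_0$. Hence $\sum_{r_i\le r}\beta_i\le Cr$, and $\sum\beta_ir_i^{-1/2}\le C$. By convexity in $\alpha$,
\begin{equation}\label{eq:whitney}
\sum_{i\ge1}\beta_ir_i^{-2\alpha}\le1-\beta_0+C\alpha .
\end{equation}

The points within horizontal distance $h$ of the boundary of their own cell form a set of measure at most $C\sum\beta_i\min\{1,h/r_i\}\le Ch^{1/2}$. Since $\rho\le1$, the Cauchy--Schwarz inequality shows that pairs of points in different cells contribute at most $C\delta^{1/2}h^{1/4}$ to $O_h(U)$.

\smallskip
\noindent\emph{The remaining squares.}
Put $\Lambda=\delta^{1/2}(h+\mu(Q))^\alpha$, and let $\pi_0=\beta_0\delta_0/\delta$ be the fraction of the mass in $\Pi_0$. By \eqref{eq:scaling}, the definition of $K$, the Cauchy--Schwarz inequality, and \eqref{eq:whitney}, the squares $\Pi_i$, $i\ge1$, contribute at most
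\[
K(h+\mu(Q))^\alpha\sum_{i\ge1}\beta_i\delta_i^{1/2}r_i^{-\alpha}
\le K\Lambda\Bigl(\sqrt{(1-\beta_0)(1-\pi_0)}+C\sqrt\alpha\Bigr).
\]

\smallskip
\noindent\emph{The improved cell.}
In case (i), $\Pi_0$ contributes at most $C^\alpha K\Lambda\sqrt{\beta_0\pi_0}$. Since $\pi_0\le\beta_0/2$,
\[
\sqrt{\beta_0\pi_0}+\sqrt{(1-\beta_0)(1-\pi_0)}\le1-\tfrac12\bigl(\sqrt{\beta_0}-\sqrt{\pi_0}\bigr)^2\le1-\beta_0/25 .
\]
In case (ii), normalization multiplies the density by $4^\nu$. So $\Pi_0$ contributes at most $2^{-\nu}C^\alpha K\Lambda\sqrt{\beta_0\pi_0}$, and
\[
2^{-\nu}\sqrt{\beta_0\pi_0}+\sqrt{(1-\beta_0)(1-\pi_0)}\le\bigl(1-(1-4^{-\nu})\beta_0\bigr)^{1/2}.
\]
In case (iii), $\delta$ is bounded below. By Proposition~\ref{prop:flat} and the trivial bound $|\Delta_h\rho|\le1$, the cell $\Pi_0$ contributes at most $C\Lambda$. The coefficient of $K\Lambda$ is then at most $\sqrt{1-\beta_0}+C\sqrt\alpha$.

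Thus, for $\alpha$ small in terms of $\gamma$, all three cases give $O_h(U)\le((1-\kappa)K+C)\Lambda$. Hence $K\le C/\kappa$, which proves \eqref{eq:claim}.

\smallskip
\noindent\emph{Removing the dissipation.}
By \eqref{eq:cutoff}, $\mu(Q_{7/8})\le C$. For small $h$, tile $Q_{7/8}$ by congruent squares of width $r\in[\sqrt h,2\sqrt h]$. By \eqref{eq:scaling}, their normalized dissipations have average at most $Cr$. Apply \eqref{eq:claim} in each square and use Jensen's inequality. This gives
\[
\int_{Q_{5/6}}|\Delta_h\rho|\le C\frac hr+C\Bigl(\frac hr+r\Bigr)^\alpha\le Ch^{\alpha/2}.
\]

\smallskip
\noindent\emph{Momentum and time increments.}
With $\rho'=\rho+\Delta_h\rho$, we have
\[
\Delta_hA^1\wedge\Delta_hA^v=\Delta_h\rho\,\Delta_hp-\rho\rho'(\Delta_hu)^2,\qquad
|\Delta_hm|\le|\Delta_h\rho|+\sqrt{\rho\rho'}\,|\Delta_hu| .
\]
So \eqref{eq:two-point} yields $\int_{Q_{3/4}}|\Delta_hU|\le Ch^{\alpha/4}$. Let $U_\ell$ be a mollification of $U$ in $x$ at scale $\ell$. By \eqref{eq:euler}, $|\partial_tU_\ell|\le C/\ell$. A time increment of length $\tau$ is therefore bounded in $L^1(Q_{5/8})$ by $C(\ell^{\alpha/4}+\tau/\ell)$. Taking $\ell=\sqrt\tau$ proves \eqref{eq:main}, with $\alpha/8$ in place of $\alpha$.
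\end{proof}

\section{Uniform control near a state of positive density}\label{sec:flat}

We now prove Proposition~\ref{prop:flat}. The reference state is $(u,c)=(0,1)$, that is, $(w,z)=(1,-1)$. Weak entropy pairs satisfy \eqref{eq:pairs} with
\[
\lambda=aw+bz,\qquad\lambda^*=az+bw,\qquad a=\frac{1+\theta}2,\qquad b=\frac{1-\theta}2 .
\]
Note that $|b|<a$. In the variables $(u,c)$, the same equations read $q_u=u\eta_u+\theta c\eta_c$ and $q_c=u\eta_c+\theta c\eta_u$. They imply
\begin{equation}\label{eq:wave}
\eta_{uu}=\eta_{cc}-\frac{2\nu-1}c\,\eta_c .
\end{equation}
We regard \eqref{eq:wave} as a wave equation in which $u$ is the time variable.

\subsection{Entropies with prescribed data}

\begin{lemma}\label{lem:cauchy}
There is an integer $J=J(\gamma)$ with the following property. If $F_0,F_1\in C^J([0,3])$ vanish on $[0,1/4]$, there is $g$, depending linearly on them, such that
\[
\eta^g(0,c)=F_0(c),\qquad\partial_u\eta^g(0,c)=F_1(c),\qquad\norm g_{C^2([-3,3])}\le C\norm{(F_0,F_1)}_{C^J}.
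\]
Moreover,
\begin{equation}\label{eq:energy}
\sup_{|u|+c\le3}|A^g|\le C\bigl(\norm{F_0}_{H^1}+\norm{F_1}_{L^2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For even $g$,
\[
\eta^g(0,c)=C_\nu\int_0^{c^2}(c^2-y)^{\nu-1/2}\,\frac{g(\sqrt y)}{\sqrt y}\,dy .
\]
This is a fractional integral of order $\nu+1/2$ in the variable $c^2$. Fix an integer $n>\nu+1/2$ and put $J=n+2$. To invert the integral, differentiate $F_i(\sqrt y)$ $n$ times and integrate to order $n-\nu-1/2$. We obtain even $C^2$ functions $g_i$, vanishing near $0$, with $\eta^{g_i}(0,\cdot)=F_i$. Since $\partial_u\eta^g=\eta^{g'}$, the function $g=g_0+\int_0^vg_1$ has the required data.

By \eqref{eq:wave}, the energy $\int_0^{3-|u|}(\eta_u^2+\eta_c^2)c^{1-2\nu}\,dc$ of $\eta=\eta^g$ is largest at $u=0$. There is no flux through $c=0$, because $\eta_u\eta_cc^{1-2\nu}=O(c^{2\nu})$. Now integrate $\eta_c$ and $\partial_c(q-u\eta)=\theta c\eta_u$ from $c=0$, and apply the Cauchy--Schwarz inequality to get \eqref{eq:energy}.
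\end{proof}

Let $R_0=\{|w-1|\le1/2,\ |z+1|\le1/2\}$. By Lemma~\ref{lem:cauchy} and uniqueness for the Cauchy problem, every $C^{J+1}$ entropy pair $(\eta,q)$ on $R_0$ has a representation
\begin{equation}\label{eq:extension}
(\eta,q)=A^g+\text{constant}\quad\text{on }R_0,\qquad\norm g_{C^2}\le C\norm\eta_{C^{J+1}(R_0)}.
\end{equation}

We also recall the one-sided entropies of \cite{Serre,PT}. They exist for any strictly hyperbolic system on a rectangle. For an entropy pair, put $N=\lambda\eta-q$. Then
\begin{equation}\label{eq:N}
N_w=\lambda_w\eta,\qquad N_z=\lambda_z\eta+(\lambda-\lambda^*)\eta_z .
\end{equation}
Fix $z_0$. Let $\Theta_\xi$ be the entropy that equals $1$ on $\{z=z_0\}$ and solves the linear ordinary differential equation $N_z=0$ on $\{w=\xi\}$. This Goursat problem has a unique solution, which is smooth in $(\xi,w,z)$ and positive on $\{w=\xi\}$. Choose its flux $\Xi_\xi$ so that $N_\xi=\lambda\Theta_\xi-\Xi_\xi$ vanishes on $\{w=\xi\}$, and write $T_\xi=(\Theta_\xi,\Xi_\xi)$. Differentiation shows that
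\begin{equation}\label{eq:onesided}
\int_k^w\varphi(\xi)\,T_\xi(w,z)\,d\xi
\end{equation}
is an entropy pair for every $k$ and every continuous $\varphi$. On $R_0$ we take $z_0=-1$. Then \eqref{eq:N} gives, near $(\xi,w,z)=(1,1,-1)$,
\begin{equation}\label{eq:speed}
\Theta_\xi=1+O(|z+1|),\qquad\Xi_\xi/\Theta_\xi=a\xi+bz+O\bigl((w-\xi)^2\bigr).
\end{equation}

\subsection{The measure of the rarefied set}

A flat solution comes with upper bounds for $w$ and $-z$. The next pairs detect the failure of a lower bound for $\min\{w,-z\}=c-|u|$, even at vacuum.

\begin{lemma}\label{lem:holes}
There is $\varepsilon_1\in(0,1/16)$ with the following property. For $k\in[1-2\varepsilon_1,1]$ and $\tau\in(0,1/4)$, there are pairs $B_1,B_2$, each of the form $A^g+\text{constant}$ with $\norm g_{C^2}\le C\tau^{-J}$, such that on $\{|u|+c\le1+\varepsilon_1\}$,
\[
|B_i|\le C\one_{\{c-|u|<k+\tau\}},\qquad B_1\wedge B_2\ge\kappa\,(k-c+|u|)_+^4-C\tau^{1/2}.
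\]
\end{lemma}

\begin{proof}
It suffices to treat $k=1$. The general case follows by using the pairs $(\eta,kq)(u/k,c/k)$ and decreasing $\varepsilon_1$.

Let $\varphi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\varphi_\tau=\varphi((c-1)/\tau)$. Let $g_1$ and $g_2$ be given by Lemma~\ref{lem:cauchy} for the data $((\rho-1)\varphi_\tau,0)$ and $(0,\rho\varphi_\tau)$, respectively. Define
\[
B_1^\tau=(1,0)-A^1+A^{g_1},\qquad B_2^\tau=(0,p(1))-A^v+A^{g_2}.
\]
By finite speed of propagation for \eqref{eq:wave}, $A^{g_i}=0$ on the triangle $\mathcal T=\{|u|+c\le1\}$. For the same reason, $\eta^{g_1}=\rho-1$ and $\eta^{g_2}=m$ on $\{c-|u|\ge1+\tau\}$, so $B_i^\tau$ is constant there.

By \eqref{eq:energy}, as $\tau\to0$ the pairs $B_i^\tau$ converge uniformly, with error $C\tau^{1/2}$, to continuous functions $B_i^0$ of $(u,c)$. These are constant on $\{c-|u|\ge1\}$ and vanish at $(0,1)$, so they vanish on that whole set. Subtracting constants of size $O(\tau^{1/2})$ from $B^\tau_i$ gives pairs $B_i$ with the required support. It remains to prove that $D=B_1^0\wedge B_2^0$ satisfies
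\begin{equation}\label{eq:D}
D\ge\kappa(1-c+|u|)_+^4\quad\text{in a neighborhood of }\mathcal T.
\end{equation}

On $\mathcal T$ we have $D=(1-\rho)(p(1)-p(\rho))-\rho u^2$ and $|u|\le1-c=\int_\rho^1\sqrt{p'(r)}\,dr/r$. Lagrange's identity gives, for $\rho>0$,
\[
D\ge\frac\rho2\int_\rho^1\!\!\int_\rho^1\Bigl(\frac{\sqrt{p'(r)}}{r'}-\frac{\sqrt{p'(r')}}r\Bigr)^2dr\,dr'.
\]
The function $r\sqrt{p'(r)}$ has positive derivative, and $D=p(1)$ at vacuum. Thus $D\ge\kappa(1-c)^4$ on $\mathcal T$, which implies \eqref{eq:D} there. By continuity, \eqref{eq:D} holds near every point of $\mathcal T$ other than $(0,1)$.

Near $(0,1)$, by symmetry, we need only consider the quadrant $\{w\le1,\ z\le-1\}$. The pairs $B_i^0=(\eta_i,q_i)$ have smooth values on its two sides. Solutions of the Goursat problem depend continuously on their data in the uniform norm, so $B_i^0$ is a smooth entropy pair on the closed quadrant. It vanishes on $\{w=1\}$. With $W=w-1$, \eqref{eq:N} gives
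\[
\eta_i=e_i(z)W+O(W^2),\qquad N_i=\tfrac a2e_i(z)W^2+O(W^3)
\]
for some smooth $e_i$. Hence $D=\eta_2N_1-\eta_1N_2=W^4\tilde D$, with $\tilde D$ continuous. The bound already proved on the side $\{z=-1\}\cap\mathcal T$ shows that $\tilde D>0$ at the vertex. This proves \eqref{eq:D}.
\end{proof}

For $0<\varepsilon\le\varepsilon_1$, define
\begin{equation}\label{eq:levels}
k_j=1-2\varepsilon+2^{-j}\varepsilon,\qquad H_j=\{c-|u|<k_j\},\qquad H=\{c-|u|<1-2\varepsilon\}.
\end{equation}
Apply Lemma~\ref{lem:holes} with $k=(k_j+k_{j+1})/2$ and $\tau\le2^{-j-2}\varepsilon$. The resulting pairs satisfy
\begin{equation}\label{eq:level-pairs}
|B_i|\le C\one_{H_j},\qquad B_1\wedge B_2\ge\kappa\varepsilon^416^{-j}\one_{H_{j+1}}-C\tau^{1/2}\one_{H_j},\qquad|\diver B_i|\le C\tau^{-J}\mu .
\end{equation}

\begin{lemma}\label{lem:tail}
For each $\varepsilon\in(0,\varepsilon_1]$ there is $\varepsilon_0\in(0,\varepsilon/2]$ such that every $\varepsilon_0$-flat solution satisfies $|H\cap Q_{1/2}|\le\mu(Q)^{1/(J+1)}$.
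\end{lemma}

\begin{proof}
Constants may depend on $\varepsilon$. Let $r_j=1/2+2^{-j-1}$ and $X_j=|H_j\cap Q_{r_j}|$. On $H_0$ we have $c<1-\varepsilon/4$, so $X_0\le C\varepsilon_0\le1$.

If the conclusion fails, then $\mu(Q)<X_j^{J+1}$ for every $j$. Use \eqref{eq:level-pairs} with $\tau=2^{-j-2}\varepsilon X_j$, and let $\psi$ be a standard cutoff between $Q_{r_{j+1}}$ and $Q_{r_j}$. Then
\[
\norm{\diver(\psi B_i)}\le C2^jX_j+C\tau^{-J}\mu(Q)\le C^{j+1}X_j .
\]
Lemma~\ref{lem:divcurl} gives $P(\psi B_i)\le C^{j+1}X_j^{1/2}$, and then $X_{j+1}\le C^{j+1}X_j^{3/2}$. If $\varepsilon_0$ is small, $X_j\to0$. So $|H\cap Q_{1/2}|=0$, a contradiction.
\end{proof}

\subsection{The estimate for flat solutions}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Fix an integer $j\ge J+2$ with $a_j=aj/(j+1)>|b|$. For $k\in[1/2,3/2]$, define on $R_0$
\[
A_k^+=\one_{\{w>k\}}\int_k^w(\xi-k)^{j-1}T_\xi\,d\xi,\qquad
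A_k^-=\one_{\{w<k\}}\int_w^k(k-\xi)^{j-1}T_\xi\,d\xi .
\]
These are entropy pairs, bounded in $C^{j-1}$ uniformly in $k$. Extend them to all states by \eqref{eq:extension}.

Let $(w,z)$ and $(w',z')$ be within $2\varepsilon$ of $(1,-1)$ in each coordinate. Let $\Delta$ denote the value at the first state minus the value at the second. If $w>w'$, then $\Delta A_k^+\wedge\Delta A_k^-=A_k^-(w',z')\wedge A_k^+(w,z)$, which vanishes unless $w'<k<w$. By \eqref{eq:speed},
\[
T_{\xi'}(w',z')\wedge T_\xi(w,z)=a(\xi-\xi')+b\Delta z+O\bigl(\varepsilon(|\Delta w|+|\Delta z|)\bigr)
\]
for $w'<\xi'<\xi<w$. Integrating, with $\kappa_j=j^{-2}\int_0^1s^j(1-s)^j\,ds$, we find
\[
\int\Delta A_k^+\wedge\Delta A_k^-\,dk=\kappa_j(\Delta w)^{2j+1}\Bigl(a_j\Delta w+b\Delta z+O\bigl(\varepsilon(|\Delta w|+|\Delta z|)\bigr)\Bigr).
\]
Both sides are symmetric in the two states, so the formula also holds for $w\le w'$. The same construction works with $w$ and $z$ exchanged. By Young's inequality, the sum of the two expressions is at least
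\[
\kappa_j(a_j-|b|-C\varepsilon)\bigl(|\Delta w|^{2j+2}+|\Delta z|^{2j+2}\bigr).
\]

Fix $\varepsilon\le\varepsilon_1$ so that this coefficient is positive, and take $\varepsilon_0$ from Lemma~\ref{lem:tail}. The lower bound applies to $U(t,x)$ and $U(t,x+h)$ unless one of the two points lies in $H$. On the remaining set, all the integrands are bounded. Apply \eqref{eq:two-point} with a cutoff between $Q_{1/4}$ and $Q_{3/8}$, and integrate in $k$. We get
\[
\int_{Q_{1/4}}|\Delta_h\rho|^{2j+2}\le Ch\bigl(1+\mu(Q)\bigr)+C\mu(Q)^{1/(J+1)}.
\]
We may assume $\mu(Q)\le1$. H\"older's inequality gives the result with $\alpha_0=1/((2j+2)(J+1))$.
\end{proof}

\section{Decay of periodic solutions}\label{sec:decay}

In this section we prove Theorem~\ref{thm:decay}. Normalizing with width $1$, we may assume that $\bar U=(1,0)$ and that the range lies in $[-L,L]$, where $L=L(\gamma,\bar\rho)$. Write $\av\cdot$ for the mean over a period. The relative energy
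\[
E(t)=\Bigl\langle\frac12\rho u^2+\frac{p(\rho)-p(1)-p'(1)(\rho-1)}{\gamma-1}\Bigr\rangle
\]
is comparable to $\av{|U-\bar U|^2}$. We use its right-continuous nonincreasing representative. The dissipation per period after time $T$ is at most $E(T)$.

We need a periodic form of Lemma~\ref{lem:divcurl}. Let $A,\tilde A$ be bounded periodic fields. Let $n=\operatorname*{ess\,sup}_{t>T}\av{|\eta|}$, let $M$ be the mass of $|\diver A|$ per period after time $T$, and define $\tilde n,\tilde M$ in the same way. Then, for $T\le t_1<t_2$,
\begin{equation}\label{eq:periodic}
\Bigl|\int_{t_1}^{t_2}\bigl(\av{A\wedge\tilde A}-\av A\wedge\av{\tilde A}\bigr)dt\Bigr|\le C(n\tilde n+n\tilde M+\tilde nM).
\end{equation}
To see this, mollify, and let $\Phi,\tilde\Phi$ be the primitives in $x$ of $\eta-\av\eta$ and $\tilde\eta-\av{\tilde\eta}$ with zero mean. Then $|\Phi|\le2n$, $|\tilde\Phi|\le2\tilde n$, and the integrand equals $\frac d{dt}\av{\Phi\tilde\eta}-\av{\Phi\diver\tilde A}+\av{\tilde\Phi\diver A}$.

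\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\varepsilon\in(0,\varepsilon_1]$ be a small number, to be fixed below.

\smallskip
\noindent\emph{Entering the flat regime.}
Apply Theorem~\ref{thm:main} on squares of size comparable to $T$, with spatial increments $h\in(0,1)$, and average in $h$. Since $E$ is monotone, this gives $E(T)\le CT^{-\alpha}$. Consequently, any sequence of such solutions, rescaled from the squares with center $(t_n,0)$ and width $t_n/2\to\infty$, converges to $\bar U$ in $L^1(Q)$. By Lemma~\ref{lem:range}, scaled to the range $[-L,L]$, there is a time $T_0(\gamma,L,\varepsilon)\ge1$ after which the range lies in $[-1-\varepsilon,1+\varepsilon]$ and $E\le1$.

Fix $T\ge T_0$ and abbreviate $E=E(T)$, which we may assume positive. Write $[G]=T^{-1}\int_T^{2T}\av G\,dt$. Put $W=w-1$, $Z=z+1$, and $d=|W|+|Z|$. Then $d$ is comparable to $|U-\bar U|$.

\smallskip
\noindent\emph{The rarefied set.}
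The sets in \eqref{eq:levels} satisfy $\av{\one_{H_j}}\le C_\varepsilon E$ for $t>T$. Apply \eqref{eq:periodic} to the pairs in \eqref{eq:level-pairs}, with $\tau=2^{-j-2}\varepsilon E^{1/(2J)}$. For them, $n\le C_\varepsilon E$, $M\le C_{\varepsilon,j}E^{1/2}$, and $|\av{B_1}\wedge\av{B_2}|\le C_\varepsilon E\av{\one_{H_j}}$. Therefore
\[
[\one_{H_{j+1}}]\le C_{\varepsilon,j}\bigl(E^{1/(4J)}[\one_{H_j}]+E^{3/2}/T\bigr).
\]
After $8J$ steps, $[\one_H]\le C_\varepsilon(E^3+E^{3/2}/T)$. Since $d\le4\varepsilon$ outside $H$,
\begin{equation}\label{eq:fifth}
[d^5]\le4\varepsilon[d^4]+C_\varepsilon(E^3+E^{3/2}/T).
\end{equation}

\smallskip
\noindent\emph{A quartic estimate.}
Constants in this step do not depend on $\varepsilon$. Extend by \eqref{eq:extension} the pairs
\[
A_1=\int_1^wT_\xi\,d\xi,\qquad A_2=\int_1^w(\xi-1)T_\xi\,d\xi .
\]
By \eqref{eq:speed} and $a-b=\theta$,
\begin{align*}
\eta_1&=W+O(d^2),& q_1-\theta\eta_1&=\tfrac a2W^2+bWZ+O(d^3),\\
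\eta_2&=\tfrac12W^2+O(d^3),& q_2-\theta\eta_2&=\tfrac a3W^3+\tfrac b2W^2Z+O(d^4).
\end{align*}
Also $\av{\eta_1}=O(E)$, because $\av{U-\bar U}=0$. It follows that
\[
\av{A_1\wedge A_2}-\av{A_1}\wedge\av{A_2}\ge\frac a{12}\av{W^4}+b\av{\eta_2}\av{WZ}-C\av{d^5}-CE\av{d^3}.
\]
We have dropped the nonnegative term $\frac a4\av{W^2}^2$. By \eqref{eq:periodic}, the integral of the left side over $(T,2T)$ is at most $CE^{3/2}$.

To handle the mixed term, apply \eqref{eq:periodic} to $A^1(U)-A^1(\bar U)$ and $A^v(U)-A^v(\bar U)$. Both are divergence free, the first has mean zero, and their wedge product is $G=-WZ+O(d^3)$. So the integral of $\av G$ over any subinterval of $(T,2T)$ is $O(E)$. The supremum and the total variation of $\av{\eta_2}$ on $(T,2T)$ are also $O(E)$. Integration by parts gives
\[
\Bigl|\int_T^{2T}\av{\eta_2}\av{WZ}\,dt\Bigr|\le CE^2+CTE[d^3].
\]
This bounds $[W^4]$, and reflection gives the same bound for $[Z^4]$. Thus
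\begin{equation}\label{eq:quartic}
[d^4]\le CE^{3/2}/T+C[d^5]+CE[d^3].
\end{equation}

\smallskip
\noindent\emph{Conclusion.}
Insert \eqref{eq:fifth} and $Ed^3\le\varepsilon d^4+C_\varepsilon E^4$ into \eqref{eq:quartic}, and fix $\varepsilon$ small enough to absorb $[d^4]$. Since $E(2T)^2\le C[d^4]$,
\[
E(2T)^2\le CE(T)^{3/2}/T+CE(T)^3 .
\]
Set $e_n=4^nE(2^n)$. Since $E(T)\le CT^{-\alpha}$, we get $e_{n+1}\le Ce_n^{3/4}+e_n/2$ for all $n\ge n_1(\gamma,L)$. Hence $e_n$ is bounded in terms of $\gamma$ and $L$, and $E(t)\le Ct^{-2}$.
\end{proof}

\section{The optimal estimate for strictly hyperbolic systems}\label{sec:general}

In Section~\ref{sec:flat}, the dependence of $\lambda$ on $z$ forced us to use high powers of the increments. To prove Theorem~\ref{thm:general}, we remove this dependence one level at a time. For each level $k$, we measure spatial distances with a positive entropy, chosen so that the characteristics carrying the value $w=k$ are at rest. We use the pairs $T_\xi$ and the quantity $N$ from \eqref{eq:N}--\eqref{eq:onesided}, now on $R=[w_-,w_+]\times[z_-,z_+]$.

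\subsection{Three entropy pairs for each level}

For $k\in[w_-,w_+]$, define $A_i=A_i^k=(\eta_i,q_i)$ by
\begin{gather*}
A_0=T_k+\int_k^wL_0\sinh(L_0(\xi-k))\,T_\xi\,d\xi,\\
A_1=\one_{\{w>k\}}\int_k^we^{L_1(\xi-k)}\,T_\xi\,d\xi,\qquad A_2=\one_{\{w<k\}}A_0 .
\end{gather*}
Clearly $A_1\wedge A_2=A_0\wedge A_2=0$.

\begin{lemma}\label{lem:three}
The constants $L_0,L_1$ can be chosen so that, uniformly in $k$,
\[
\eta_0\ge\kappa,\qquad\eta_1\ge0,\qquad A_0\wedge A_1\ge\kappa(w-k)_+^2\qquad\text{on }R.
\]
\end{lemma}

\begin{proof}
Let $\Theta^\circ$ be the value of $\Theta_\xi(w,z)$ at $\xi=w$. Then $\Theta^\circ\ge\kappa$ and $\Theta_\xi=\Theta^\circ+O(|w-\xi|)$. The entropy $\eta_0$ is the integral of $\Theta_\xi$ against a positive measure of mass $\cosh(L_0(w-k))$, under which the mean of $|w-\xi|$ is at most $1/L_0$. So $\eta_0\ge\kappa$ for a large $L_0$, which we fix. In the same way, $\eta_1\ge0$ for large $L_1$.

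Let $w>k$. The function $N^0=\lambda\eta_0-q_0$ vanishes at $w=k$. By \eqref{eq:N}, for $k\le\xi\le w$,
\[
A_0\wedge T_\xi=\Theta_\xi N^0-\eta_0N_\xi=\Theta_\xi\int_k^w\lambda_w\eta_0-\eta_0\int_\xi^w\lambda_w\Theta_\xi,
\]
where the integrals are taken at fixed $z$. We average this with the weight $e^{L_1(\xi-k)}$. The expression equals $\lambda_w\eta_0\Theta^\circ(\xi-k)+O((w-k)^2)$, and the mean of $\xi-k$ is at least $(w-k)/2$. So the average is at least $\kappa(w-k)$ when $w-k\le d_0$, for some $d_0>0$ independent of $L_1$. When $w-k\ge d_0$, the expression is at least $\kappa d_0-C(w-\xi)$, and the mean of $w-\xi$ is at most $1/L_1$. A large $L_1$ gives the result, since the weight has total mass at least $w-k$.
\end{proof}

\subsection{The interaction functional}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\psi\ge0$ be a smooth cutoff in $Q$, equal to $1$ on $Q_{7/8}$. Let $\phi$ be smooth, nonincreasing, and compactly supported on $[0,\infty)$, with $\phi(0)=1$ and $\phi'\le-\kappa$ on $[0,\sup\eta_0]$. Let $h>0$ be small.

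Mollify the fields $A_i^k(U)$ and the measure $\mu$ in $(t,x)$ with the same nonnegative kernel, keeping the notation. A prime denotes evaluation at $(t,x')$. Define
\[
Y=\int_x^{x'}\eta_0(t,\cdot),\qquad I_k(t)=\iint_{x<x'}\psi(t,x)\,\phi(Y/h)\,\eta_1\eta_2'\,dx\,dx'.
\]
By Lemma~\ref{lem:three}, the integrand vanishes unless $x'-x\le Ch$. Put $\mu_i=\diver A_i$. Since $\partial_tY=q_0-q_0'+\int_x^{x'}\mu_0$, integration by parts gives
\begin{equation}\label{eq:interaction}
\begin{aligned}
\frac{dI_k}{dt}={}&\int\psi\,A_1\wedge A_2\,dx+\mathcal R_k\\
&+\frac1h\iint_{x<x'}\psi\,|\phi'(Y/h)|\bigl(\eta_2'\,A_0\wedge A_1-\eta_1\,A_0'\wedge A_2'\bigr),
\end{aligned}
\end{equation}
where
\[
\mathcal R_k=\iint_{x<x'}\Bigl(\phi\,\eta_2'\,A_1\cdot\nabla\psi+\frac{\psi\phi'}h\,\eta_1\eta_2'\int_x^{x'}\mu_0+\psi\phi\,\mu_1\eta_2'+\psi\phi\,\eta_1\mu_2'\Bigr).
\]

We claim that
\begin{equation}\label{eq:remainder}
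\Bigl|\iint\mathcal R_k\,dk\,dt\Bigr|\le Ch\bigl(1+\mu(Q)\bigr).
\end{equation}
For the first two terms this follows from $x'-x\le Ch$ and $|\mu_0|\le C\mu$. For the others, note that after mollification \eqref{eq:finite} holds at each point for all entropies at once. So the entropy may be chosen depending on the point.

If $G$ is bounded, then $\int G(k)A_1^k\,dk$ has the form \eqref{eq:onesided}, with a weight of Lipschitz norm at most $C\norm G_\infty$. If $G$ is Lipschitz, then $\int G(k)A_2^k\,dk=\int_w^{w_+}G(k)A_0^k\,dk$ is an entropy pair, because $N^0=0$ at $w=k$. Approximating the weights by smooth ones, we obtain the pointwise bounds
\[
\Bigl|\int G(k)\mu_1\,dk\Bigr|\le C\norm G_\infty\,\mu,\qquad
\Bigl|\int G(k)\mu_2\,dk\Bigr|\le C\norm G_{W^{1,\infty}}\,\mu .
\]
In the third term of $\mathcal R_k$, we take $G(k)=\int_{x'>x}\psi\phi\,\eta_2'\,dx'$, which is $O(h)$. In the fourth, we take $G(k)=\int_{x<x'}\psi\phi\,\eta_1\,dx$. Its $W^{1,\infty}$ norm is $O(h)$, since $|\partial_k\eta_1|\le C$ and $|\partial_kY|\le Ch$. This proves \eqref{eq:remainder}.

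Integrate \eqref{eq:interaction} in $t$ and $k$, and remove the mollification by dominated convergence. The products $A_1\wedge A_2$ and $A_0\wedge A_2$ disappear. Lemma~\ref{lem:three} gives
\[
\int\eta_2'\,A_0\wedge A_1\,dk\ge\kappa\int\one_{\{w'<k\}}(w-k)_+^2\,dk=\frac\kappa3(w-w')_+^3 .
\]
Keeping only $0<x'-x<h$, we find
\[
\frac1h\int_0^h\!\int_{Q_{7/8}}(-\Delta_\ell w)_+^3\,dy\,d\ell\le Ch\bigl(1+\mu(Q)\bigr).
\]
The hypotheses are invariant under $(t,x)\mapsto(-t,-x)$, which gives the same bound for the other sign on $Q_{5/6}$. They are also symmetric in $w$ and $z$. Write an increment of length $h$ as the sum of increments of lengths $\ell$ and $h-\ell$, and average over $\ell\in(0,h)$. This yields
\[
\int_{Q_{3/4}}|\Delta_hU|^3\le Ch\bigl(1+\mu(Q)\bigr).
\]

Finally, let a subscript $h$ denote mollification in $x$ at scale $h$. By the last estimate, both $U-U_h$ and $h\,\partial_tU_h=-h\,\partial_x(F(U))_h$ have $L^3(Q_{2/3})$ norm at most $C(h(1+\mu(Q)))^{1/3}$. This bounds the time increments of length $h$. For increments bounded away from zero, the estimate follows from the boundedness of $U$.
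\end{proof}

\end{document}
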